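# Exponential equidistribution of saddle periodic points in the attracting sets of $\mathbb P^k$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the periodic points of any attracting set, or quasi-attractor, of a holomorphic endomorphism of $\mathbb P^k(\mathbb C)$ equidistribute exponentially fast towards its equilibrium measures. When the set is non-trivial, all but an exponentially small proportion of them are saddles lying in the supports of these measures. This extends a theorem of Daurat, obtained in $\mathbb P^2$, without a rate, under topological and dissipativity assumptions.

## 1. Introduction

Let $f$ be a holomorphic endomorphism of $\mathbb P^k$ of degree $d\ge2$, with Green current $T$. Its periodic points equidistribute towards $T^k$ [BD], at an exponential speed [DDK1]. These results say nothing about proper attracting sets, which are disjoint from $\operatorname{supp}T^k$ and contain a vanishing proportion of the periodic points.

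A *trapping region* is a non-empty open set $U$ with $f(\overline U)\subset U$. Its *attracting set* is $\mathcal A=\bigcap f^n(U)$. A *quasi-attractor* is a decreasing intersection of attracting sets. Such a set has *dimension* $s$ if it meets $\operatorname{supp}T^s$ but not $\operatorname{supp}T^{s+1}$. For $s=0$ it is a finite union of sinks, and for $s=k$ it is $\mathbb P^k$, see [Taf]. We therefore assume $1\le s\le k-1$ and put $p=k-s$. We write $\mathrm{Per}_n(X)$ for the set of fixed points of $f^n$ in $X$.

Our starting point is the periodic point assertion in the main theorem of [Dau].

**Theorem 1.1** ([Dau, Theorem 1.2(b)]). *Let $k=2$. Assume that $U$ is a tubular neighbourhood of a curve, and that either $\mathcal A$ has small topological degree or $f$ has small Jacobian near $\mathcal A$. Then $d^{-n}\sum_{x\in\mathrm{Per}_n(\mathcal A)}\delta_x\to T\wedge T^u$, where $T^u$ is the invariant current supported in $U$.*

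We remove all these assumptions and obtain a rate. In general there are several limit measures. Let $\mathcal C(X)$ be the set of positive closed currents of bidimension $(s,s)$ and mass one supported in $X$, and let $\Lambda=d^{-s}f_*$. We call $\tau\in\mathcal C(\mathbb P^k)$ an *elementary attracting current* if, for some $q\geq1$ and some trapping region $D\supset\operatorname{supp}\tau$ of $f^q$,
$$\Lambda^{qn}R\to\tau\quad\text{for every continuous form }R\in\mathcal C(D).\tag{1.1}$$
Its *period* is the least $q$ with $\Lambda^q\tau=\tau$. These currents were constructed by Dinh [Din] under geometric assumptions, and by Taflin [Taf] in general.

**Theorem 1.2.** *Let $\mathcal A$ be an attracting set or a quasi-attractor of dimension $s$. It supports finitely many elementary attracting currents $\tau_1,\dots,\tau_N$, with $N\ge 1$. Let $q_i$ be their periods and $\nu_i=\tau_i\wedge T^s$. Each $\nu_i$ has $s$ Lyapunov exponents $\ge\frac12\log d$ and $p$ negative ones.*

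*Fix $0<\gamma_+<\frac12\log d$, and $\gamma_->0$ such that all the negative exponents are less than $-\gamma_-$. Let $\mathrm{Sad}_n$ be the set of $x\in\mathrm{Per}_n(\bigcup_i\operatorname{supp}\nu_i)$ such that $D_xf^n$ has $s$ eigenvalues of modulus $>e^{n\gamma_+}$ and $p$ of modulus $<e^{-n\gamma_-}$.*

*Then there are $C>0$ and $\lambda<1$ such that*
$$\Big|d^{-sn}\sum_{x\in Q_n}\psi(x)-\sum_{i:\ q_i\mid n}\langle\nu_i,\psi\rangle\Big|\le C\lambda^n\|\psi\|_{C^2}$$
*for all $n\geq 1$, all $\psi\in C^2(\mathbb P^k)$ and all sets $\mathrm{Sad}_n\subset Q_n\subset\mathrm{Per}_n(\mathcal A)$, counted with or without multiplicity.*

Interpolation gives an exponential rate for Hölder observables too. The rate cannot be made independent of $f$, even for $k=d=2$ (Proposition 8.1).

**Corollary 1.3.** *Every quasi-attractor contains periodic points. In the setting of Theorem 1.2, saddle points are dense in each $\operatorname{supp}\nu_i$, and*
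$$\#\mathrm{Per}_n(\mathcal A)=\#\{i:q_i\mid n\}\,d^{sn}+O(\lambda^nd^{sn}).$$

Daurat follows the method of Bedford, Lyubich and Smillie [BLS]: Pesin theory produces saddles, and the Lefschetz formula shows that few other periodic points remain. Her more general statement [Dau, Section 6] still assumes that the measure is hyperbolic and that $U$ retracts on a curve. For invertible maps, see [LZ] for Kähler automorphisms and [DDK2] for an exponential rate for Hénon maps of $\mathbb C^2$.

Our proof needs the hyperbolicity of $\nu_i$ and an exponential speed in (1.1). These appear under extra assumptions in [Taf0, DT] and are left open in [Taf], so we first prove them in the form we use. We then compute the distribution of the fixed points of $\theta\circ f^n$, for a random automorphism $\theta$ exponentially close to the identity. Most of these points are shadowed by true saddles. Finally, although the cohomology of $U$ is unknown, the Lefschetz formula shows that $\#\mathrm{Per}_n(\mathcal A)$ is a finite sum of exponentials. This turns an error $o(d^{sn})$ into an exponentially small one.

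We borrow the deformation of currents by automorphisms from [Din, DS], the trapping region generated by a current from [Taf], and the use of exponentially small scales from [DDK1, DDK2]. The matrices $P_n$ of Section 4 are those of Kalman filtering (see [Bou]). Our closing lemma is in the spirit of Katok [Kat], with a hyperbolicity criterion of the type used by Mañé [Man].

Section 2 collects preliminaries. Sections 3 to 6 treat one attracting current, and Section 7 deduces Theorem 1.2. Section 8 discusses sharpness.

## 2. Preliminary

### 2.1. Attracting sets and currents

Positivity means strong positivity; see [Dem] for the calculus of currents. The letters $C,\delta,\alpha$ denote positive constants which may change from line to line. We write $\|S\|$ for the mass of a current and $|S|=\sup\{|\langle S,\beta\rangle|:\|\beta\|_{C^2}\le1\}$. We fix a trapping region $U$ of dimension $s$.

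**Theorem 2.1** ([Taf, Proposition 1.1, Theorems 1.2 and 1.3, Corollary 1.5]). *A trapping region $V\subset U$ meets $\operatorname{supp}T^s$ if and only if $\mathcal C(V)\neq\emptyset$. In that case it supports an elementary attracting current. If $\tau\in\mathcal C(U)$ satisfies (1.1), then $\tau\wedge T^s$ is ergodic for $f^q$.*

Let $\omega$ be the Fubini–Study form, $\omega_n=f^{n*}\omega$ and $L=d^{-s}f^*$. We have $T=\omega+dd^cg$ with $g$ Hölder continuous, and
$$T_n:=d^{-n}\omega_n=T-d^{-n}dd^c(g\circ f^n).$$
For $R,R'\in\mathcal C(\mathbb P^k)$ we have $f_*(R\wedge T^s)=\Lambda R\wedge T^s$ and
$$|R\wedge(T^s-T_n^s)|\le Cd^{-n},\qquad |(R-R')\wedge T^s|\le C|R-R'|^\alpha.\tag{2.1}$$
The first bound is an integration by parts. The second follows from it and $\|T_n\|_{C^2}\le C^n$, by optimizing in $n$.

Regularizing $T^{s+1}$ gives a smooth closed form vanishing on $\overline U$. Hence there is a smooth real $(s,s)$-form $\phi$ with
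$$dd^c\phi=\omega^{s+1}\quad\text{on }U.$$
For $V\subset U$ compact, put
$$b_{q,n}(V)=d^{-sn}\int_V\omega^{k-q}\wedge\omega_n^q,\qquad a_n(V)=b_{s+1,n}(V).$$
By cohomology, $b_{q,n}\le d^{(q-s)n}$. For $q>s$, we have $\omega^q=dd^c(\phi\wedge\omega^{q-s-1})$ on $U$. Integrating by parts against a cut-off gives
$$b_{q,n}(V)\le Cb_{q-1,n}(V')\qquad(q>s)\tag{2.2}$$
for any compact neighbourhood $V'\subset U$ of $V$. In particular $a_n(V)$ is bounded.

Let $\Omega$ be a smooth $(p,p)$-form, $0\le j\le n$, and $S=\Lambda^n((\psi\circ f^j)\Omega)$. The Cauchy–Schwarz inequality and $\int\omega^p\wedge\omega_j\wedge\omega_n^{s-1}=d^{j+(s-1)n}$ give
$$\|S\|+d^{(n-j)/2}\|dS\|\le C\|\psi\|_{C^1}\|\Omega\|_{C^1}.\tag{2.3}$$

### 2.2. Random automorphisms

Let $z\mapsto\theta_z$ be a holomorphic chart of $\mathrm{Aut}(\mathbb P^k)$, defined near a closed unit ball, with $\theta_0=\mathrm{id}$ and image as small as needed. Put $W_r=\{\theta_z:|z|<r\}$ and $W=W_1$. Fix a smooth radial probability density, positive exactly on the open unit ball. Let $\mathbb E_r$ denote the average over $\theta=\theta_{rz}$ for this density. Put $K_rS=\mathbb E_r\theta_*S$ and $K=K_1$.

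The form $K_rS$ is smooth. For $S$ of bounded mass, it depends continuously on $S$, from the weak to the smooth topology. If $S\geq0$, it is strictly positive on $W_r\cdot\operatorname{supp}S$. See [DS] and [Taf, Section 2].

Let $\theta(\zeta)$ be a holomorphic disc in $W$, and put $F(\zeta,x)=\theta(\zeta)x$ and $\pi(\zeta,x)=\zeta$. For a closed current $S$, pulled back to the product, Stokes' formula gives
$$dd^c_\zeta\langle\theta(\zeta)_*S,\beta\rangle=\pi_*(S\wedge F^*dd^c\beta).\tag{2.4}$$
If $S$ is not closed, there is an extra term with density $O(\|dS\|\,\|\beta\|_{C^1})$.

The average $\mathbb E_r[\{x=\theta y\}]$ is a smooth form on $\mathbb P^k\times\mathbb P^k$. Each of its $C^l$ norms is bounded by a power of $2/r$. Using Fourier series in charts, write it as $\sum_i\Omega_i(x)\wedge\beta_i(y)$, with forms of pure bidegree and
$$\sum\|\Omega_i\|_{C^2}\|\beta_i\|_{C^2}\le Cr^{-C}.$$
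Let $\sum'$ be the sum over the terms where $\beta_i$ has bidegree $(s,s)$. For $S$ of bidimension $(s,s)$ and $\beta$ of bidegree $(s,s)$,
$$K_rS=\sum\nolimits'\langle S,\beta_i\rangle\Omega_i,\qquad \mathbb E_r\theta^*\beta=\sum\nolimits'\langle\Omega_i,\beta\rangle\beta_i.\tag{2.5}$$

**Lemma 2.2.** *Let $V,V'$ be as in (2.2), and let $h$ be a continuous function supported in $V$. Then*
$$\Big|d^{-sn}\,\mathbb E_r\!\!\sum_{x=\theta f^n(x)}\!\!h(x)-\sum\nolimits'\langle\Lambda^n(h\Omega_i),\beta_i\rangle\Big|\le Cr^{-C}\|h\|_\infty\big(d^{-n}+a_n(V')\big)^{1/2}.$$

*Proof.* For almost every $\theta$, the graph of $f^n$ is transverse to $\{x=\theta y\}$. By Fubini, the expected sum equals $\sum_i\int h\,\Omega_i\wedge f^{n*}\beta_i$. If $\beta_i$ has bidegree $(q,q')$, Cauchy–Schwarz bounds its term by
$$Cd^{sn}\|h\|_\infty\|\Omega_i\|_\infty\|\beta_i\|_\infty\big(b_{q,n}(V)b_{q',n}(V)\big)^{1/2}.$$
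For $(q,q')\ne(s,s)$, apply the bounds of Section 2.1. ∎

## 3. Convergence towards an attracting current

In Sections 3 to 6 we fix $\tau$ satisfying (1.1) with $q=1$ and $D\subset U$. We put $\nu=\tau\wedge T^s$ and denote its exponents by $\chi_1\ge\dots\ge\chi_k\ge-\infty$.

Take $W$ so small that $\overline W\cdot f(\overline D)\subset D$. The open sets $O^1=W\cdot\operatorname{supp}\tau$ and $O^{j+1}=W\cdot f(O^j)$ increase with $j$. Let $O$ be their union and $E=f(\overline O)$. Then $O=W\cdot E\Subset D$, so $O$ is a trapping region. Moreover $\Lambda$ maps $\mathcal C(\overline O)$ to $\mathcal C(E)$, and $K_r$ maps $\mathcal C(E)$ to $\mathcal C(\overline O)$.

Adding a multiple of $\omega^s$ to $\phi$, assume $\langle\tau,\phi\rangle=0$. Define
$$\Phi_n(S)=\langle\Lambda^nS,\phi\rangle,\qquad M_n=\max_{\mathcal C(\overline O)}\Phi_n.$$
The sequence $M_n\geq 0$ is non-increasing. By (2.4), $z\mapsto\Phi_n(\theta_{z*}R)$ is plurisubharmonic (psh) for $R\in\mathcal C(E)$. In particular $\Phi_n(K_rR)\ge\Phi_n(R)$.

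**Lemma 3.1.** *Let $V\subset O$ be compact. Some smooth $R_0\in\mathcal C(\overline O)$ is strictly positive on $V$. There are $C,J$ such that, with $\Delta_n=M_n-M_{n+J}$,*
$$a_n(V)\le C\Delta_n,\qquad M_n\le\Phi_n(K_r\tau)+C\Delta_n\log(1/r)\quad(0<r\le1/4).\tag{3.1}$$

*Proof.* Let $V'\subset O$ be a compact neighbourhood of $V\cup\overline W_{1/2}\cdot E$, and choose $j$ with $V'\subset O^j$. The form $R_0=(K\Lambda)^{j-1}K\tau$ is strictly positive on $V'$.

The family $K\mathcal C(E)$ is compact in the $C^0$ topology, so (1.1) holds uniformly on it. For a large $i$, the operator $Q=(K\Lambda)^{j-1}K\Lambda^iK\Lambda$ therefore satisfies $QR\ge\delta\omega^p$ on $V'$ for all $R\in\mathcal C(\overline O)$.

Put $J=i+j$ and let $R$ maximize $\Phi_{n+J}$. The submean inequality gives $\Phi_n(QR)\ge M_{n+J}$. The linear form $S\mapsto M_n\langle S,\omega^s\rangle-\Phi_n(S)$ is non-negative on positive closed currents supported in $\overline O$, and is at most $\Delta_n$ at $QR$. Let $S$ be a smooth closed real form supported in $V'$. Evaluating at $QR\pm\varepsilon S$ gives
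$$|M_n\langle S,\omega^s\rangle-\Phi_n(S)|\le C\Delta_n\|S\|_\infty.$$

Taking $S=dd^c\xi\wedge\omega^{p-1}$, with $\xi$ a cut-off equal to $1$ on $V$, gives the first inequality. Taking $S=K_{1/4}\tau$ gives $\Phi_n(K_{1/4}\tau)\ge M_n-C\Delta_n$. The function $\Phi_n(K_r\tau)$ is convex in $\log r$ and at most $M_n$ for $r=1/2$. The second inequality follows. ∎

**Lemma 3.2.** *If $A$ is large, every positive current $S$ of bidimension $(s,s)$ supported in $E$, with $\|S\|\le2$ and $\|dS\|\le A^{-n}$, satisfies*
$$|\Lambda^n(S-K_{1/4}S)|\le Cn(\Delta_n+2^{-n}).$$

*Proof.* Let $\beta$ be real with $\|\beta\|_{C^2}\le1$. Put $u(z)=\langle\theta_{z*}S,L^n\beta\rangle$ and $v(z)=C\Phi_n(\theta_{z*}S)+C2^{-n}|z|^2$. Since $\pm dd^c\beta\le C\omega^{s+1}$, formula (2.4) shows that $v$ and $v\pm u$ are psh.

Their Laplacians have mass $O(a_n(\overline W_{1/2}\cdot E)+2^{-n})$ on $\{|z|<1/2\}$, because the maps $z\mapsto\theta_zx$ are submersions. Their Lipschitz constants are at most $C^n$. Apply Jensen's formula between the radii $(2C)^{-n}$ and $1/4$, and use (3.1). For each of these functions, the means on spheres of radius $\le1/4$ differ from the value at $0$ by $O(n(\Delta_n+2^{-n}))$. The same then holds for $u$. ∎

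Let $\mathcal S_n$ be the set of positive currents $S$ of bidimension $(s,s)$ supported in $\overline O$ with $\|S\|\le1$ and $\|dS\|\le A^{-n}$. Put
$$e_n=\sup_{S\in\mathcal S_n}\big|\Lambda^nS-\|S\|\tau\big|.$$

**Proposition 3.3.** *We have $\Lambda^nR\to\tau$ uniformly on $\mathcal C(\overline O)$. Moreover, for suitable $A,m$ and all large $n$,*
$$e_{n+m}\le\tfrac12e_n+Cn(M_n+2^{-n}).\tag{3.2}$$

*Proof.* Since $\sum\Delta_n<\infty$, we have $n\Delta_n\to0$ along a subsequence. Along it, Lemma 3.2 and (1.1) give uniform convergence on $\mathcal C(E)$. The sets $\Lambda^n\mathcal C(\overline O)$ decrease, so the first assertion follows.

Take $R_0$ strictly positive on $\overline W_{1/4}\cdot E$. Choose $m\geq1$ such that $\pm16K_{1/4}(\Lambda^mR-\tau)\le R_0$ for all $R\in\mathcal C(\overline O)$. For $S\in\mathcal S_{n+m}$, put
$$S'=K_{1/4}(\Lambda^mS-\|S\|\tau).$$
As $n\to\infty$, the weak limits of such $S$ are closed. Hence $\pm8S'\le R_0$ for large $n$. If $A$ is large in terms of $m$, then $\|d\Lambda^mS\|\le A^{-n}$ and $S_1=(R_0+8S')/2\in\mathcal S_n$. Also $\langle S',\omega^s\rangle=O(A^{-n})$ by Stokes' formula.

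Since $S'=(2S_1-R_0)/8$, we get $|\Lambda^nS'|\le\frac38e_n+O(A^{-n})$. Lemma 3.2, applied to $\Lambda^mS$ and to $\tau$, gives (3.2). ∎

## 4. Large deviations for the derivative

Call a sequence of Borel sets $X_n$ *negligible* if
$$\sup_{R\in\mathcal C(\overline O)}(R\wedge T^s+R\wedge T_n^s)(X_n)\le Ce^{-\delta n}.$$
Let $\sigma_{1,n}\ge\dots\ge\sigma_{k,n}$ be the singular values of $Df^n$. Fix $c>-\log d$. For a tangent vector $v$, put $|v|_i=e^{ci/2}\|Df^iv\|$. Define
$$\Theta_n=\sum_{i=0}^ne^{ci}\omega_i,\qquad u_n=\log(\Theta_n^k/\omega^k).$$
Thus $\Theta_n(v)=\sum_{i\le n}|v|_i^2$ and $0\le u_{n+1}-u_n\le C$. In this section constants may depend on $c$, but not on $R\in\mathcal C(\overline O)$, $n$ or $t$.

### 4.1. Weighted masses

Let $H$ be a volume form which is a positive combination of products of $k$ forms $\omega_i$, with $i$ in a finite set $\mathcal J$. Then
$$dd^c\log(H/\omega^k)\ge-4k\sum_{i\in\mathcal J}\omega_i.\tag{4.1}$$
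Indeed, if $\tilde f_i$ is a local lift of $f^i$ to $\mathbb C^{k+1}$, then $|\tilde f_i|^4\omega_i$ is a sum of Hermitian squares of holomorphic $1$-forms. So in an affine chart $\prod_{i\in\mathcal J}|\tilde f_i|^{4k}H/\omega^k$ is a sum of squared moduli of holomorphic functions, and its logarithm is psh.

By (4.1), the closed form
$$\Xi'_n=d^{-n}\Big(dd^cu_n+8k\sum_{i\le n}\omega_i+e^{-cn}\Theta_n\Big)$$
dominates $\pm d^{-n}dd^cu_n$ and $d^{-n}e^{-cn}\Theta_n\ge T_n$. For a real number $t$, put
$$w_n=e^{tu_n},\qquad Z_n=\int w_nR\wedge T^s,\qquad \mathfrak m_n=Z_n^{-1}w_nR\wedge T^s.$$
Then $dd^cw_n\ge-|t|d^nw_n\Xi'_n$.

We use the following inequality repeatedly. Let $w>0$ be smooth with $dd^cw\ge-w\Gamma$, where $\Gamma\geq 0$. Let $Q$ be positive closed of bidimension $(1,1)$, and let $h$ be a difference of continuous quasi-psh functions. Then
$$\Big|\int w\,Q\wedge dd^ch\Big|\le\operatorname{osc}(h)\int w\,Q\wedge\Gamma.\tag{4.2}$$
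To see it, integrate by parts after replacing $h$ by $h-\max h$, and then by $h-\min h$.

**Lemma 4.1.** *There are $B\ge1$ and $t_0\in(0,1)$ such that $\Xi_n=\Xi_n'+BT$ satisfies $\int w_nR\wedge\Xi_n^s\le CZ_n$ for $|t|\le t_0$.*

*Proof.* Call the integral $I_n$, and put $\vartheta=\max(1,e^{-c})/d<1$. From the definitions,
$$\Xi_{n+1}\le\Xi+dd^ch,\qquad\text{with }\ \Xi=\vartheta\Xi_n'+(B+8k+1)T,\quad\operatorname{osc}h\le Cd^{-n}.$$
Replacing the $s$ factors one at a time by means of (4.2) gives
$$I_{n+1}\le e^{C|t|}\int w_nR\wedge\Xi^s.$$
Choose $B$ with $\vartheta':=\vartheta(1+(8k+1)/B)^s<1$. Comparing the binomial expansions of $\Xi^s$ and $\Xi_n^s$ gives $I_{n+1}\le e^{C|t|}(\vartheta'I_n+CZ_n)$. Since $Z_{n+1}\ge e^{-C|t|}Z_n$, the ratio $I_n/Z_n$ stays bounded for small $t$. ∎

From now on $|t|\le t_0$.

**Lemma 4.2.** *Let $\Gamma$ be a smooth positive closed form with $\Gamma\le\Xi_n+d^{-n}dd^ch$, where $h$ is smooth and $|t|\operatorname{osc}h\le1$. Let $\gamma$ be smooth, with $|\gamma|\le C'$ and $dd^c\gamma\ge-C'd^n\Gamma$. Then, with $C$ depending on $C'$,*
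$$\Big|\int e^\gamma w_nR\wedge(T^s-T_{n+l}^s)\Big|\le Cd^{-l}Z_n\qquad(l\geq 0).$$

*Proof.* Write $T^s-T_{n+l}^s=d^{-n-l}dd^c(g\circ f^{n+l})\wedge\sum_iT^i\wedge T_{n+l}^{s-1-i}$. By (4.2) for $w=e^\gamma w_n$, the left side is at most
$$Cd^{-l}\sum_i\int w_nR\wedge(\Gamma+\Xi_n)\wedge T^i\wedge T_{n+l}^{s-1-i}.$$
By (4.2) for $w=w_n$, each factor can be replaced by $\Xi_n$ at a bounded cost. Conclude with Lemma 4.1. ∎

### 4.2. The expanding directions

Consider the Hermitian endomorphism
$$P_n(x)=e^{cn}D_xf^n\,\Theta_n^{-1}(D_xf^n)^*$$
of the tangent space at $f^n(x)$. Equivalently,
$$\langle P_n(x)y,y\rangle=\sup_{v\ne0}e^{cn}|\langle D_xf^nv,y\rangle|^2/\Theta_n(v).\tag{4.3}$$
Its eigenvalues $1\ge\mu_{1,n}\ge\dots\ge\mu_{k,n}\ge0$ are those of $e^{cn}\omega_n$ relative to $\Theta_n$. Put $H_m=\sum_{i=1}^me^{ci}(Df^i)^*Df^i$. Then
$$D_{n,m}:=u_{n+m}-u_n=\log\det\big(1+P_n\,(H_m\circ f^n)\big).$$
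By (4.3), for $j\le n$,
$$P_n\le P_j\circ f^{n-j},\qquad\text{hence}\qquad D_{n,m}\le D_{j,m}\circ f^{n-j}.\tag{4.4}$$

**Lemma 4.3.** *Let $0<\eta<1$. Then $(R\wedge T_n^s)(\mu_{s,n}<\eta)\le C\eta$. If $|t|\log(2/\eta)\le1$, then $\mathfrak m_n(\mu_{s,n}<\eta)\le C\eta^\alpha$.*

*Proof.* Let $\rho=(e^{cn}\omega_n)^s\wedge\Theta_n^{k-s}/\Theta_n^k$. Diagonalizing, we get $\rho\le\mu_{s,n}$ and $T_n^s\le C\rho\,(\Xi_n')^s$. The first bound follows from Lemma 4.1 with $t=0$.

Next put $h=\log(\rho+\eta)$ and $\gamma=\log(\rho+2\eta)-h$. By (4.1), Lemma 4.2 applies with
$$\Gamma=d^{-n}\Big(dd^c(u_n+h)+4k\sum_{i\le n}\omega_i\Big).$$
It also applies to the zero function. Since $e^\gamma-1=\eta/(\rho+\eta)$ and $T_{n+l}\le C^lT_n$, we obtain for $l\geq 1$
$$\int\frac{\eta}{\rho+\eta}\,d\mathfrak m_n\le Cd^{-l}+\frac{C^l}{Z_n}\int\frac{\eta}{\rho+\eta}\,w_nR\wedge T_n^s\le Cd^{-l}+C^l\eta.$$
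Optimize in $l$. ∎

Take $t=0$, $R=\tau$ and $\eta$ small. Since $\Theta_n\ge\omega$, we have $\sigma_{s,n}^2\ge\eta e^{-cn}$ on a set of $\nu$-measure at least $1/2$. As $c>-\log d$ is arbitrary,
$$\chi_s\ge\tfrac12\log d.\tag{4.5}$$

### 4.3. Finite-time splitting

Let $\mathcal I=\{c:-\log d<c<-2\chi_{s+1}\}$. We assume $c\in\mathcal I$ in this subsection; Section 5 shows that $\mathcal I$ is not empty.

Almost everywhere for $\nu$, we have $u_n/n\to\ell:=\sum_{i\le s}(2\chi_i+c)$. The lower bound comes from $\Theta_n\ge\omega+e^{cn}\omega_n$. The upper bound is Hadamard's inequality in a basis adapted to the Oseledets filtration. By (4.4), $\langle\nu,D_{j,1}\rangle$ therefore decreases to $\ell$. Also $\mu_{s+1,j}\le e^{cj}\sigma_{s+1,j}^2\to0$ almost everywhere.

**Proposition 4.4.** *For every $\varepsilon>0$, the sets $\{|u_n-n\ell|>\varepsilon n\}$ are negligible.*

*Proof. Step 1.* We show that, for fixed $j$, $f^{n-j}_*\mathfrak m_n\to\nu$ as $t\to0$ and $n\to\infty$, uniformly in $R$.

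Fix a large $i$ and put $n'=n-j-i$. The density of $\mathfrak m_n$ relative to $\mathfrak m_{n'}$ tends uniformly to $1$. The currents $S=\Lambda^{n'}(w_{n'}R)/Z_{n'}$ have bounded mass by Lemma 4.1. With $Q=R\wedge T_{n'}^{s-1}$, Cauchy–Schwarz and Stokes give
$$\|dS\|^2\le\frac{Ct^2}{d^{n'}Z_{n'}}\int w_{n'}\,du_{n'}\wedge d^cu_{n'}\wedge Q=\frac{-Ct}{d^{n'}Z_{n'}}\int w_{n'}\,dd^cu_{n'}\wedge Q\le C|t|.$$
So any limit $S_\infty$ of $S$ is closed. For a smooth $\psi>0$, Lemma 4.2 with $\Gamma=T_{n'}$ gives
$$\langle\mathfrak m_{n'},\psi\circ f^{n'+i}\rangle=\langle S,(\psi\circ f^i)T_l^s\rangle+O_{\psi,i}(d^{-l}).$$
Thus the limits of $f_*^{n-j}\mathfrak m_n$ have the form $\Lambda^iS_\infty\wedge T^s$, with $S_\infty\in\mathcal C(\overline O)$. Since $i$ is arbitrary, Proposition 3.3 concludes.

*Step 2.* Given $m$ and $\eta\in(0,1)$, there is $\eta'>0$ such that the conditions $\mu_{s,n}\ge\eta$ and $\mu_{s+1,j}\circ f^{n-j}\le\eta'$ imply
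$$D_{n,m}\ge D_{j,m}\circ f^{n-j}-k\log(1/\eta)-1.\tag{4.6}$$
The matrices involved range over a compact set, so it suffices to prove this for $\eta'=0$ without the term $-1$. In that case $\bar P=P_j\circ f^{n-j}$ has rank at most $s$. As $P_n\le\bar P\le 1$ and $\mu_{s,n}\ge\eta$, the two matrices have the same range, and $P_n\ge\eta\bar P$. This gives the claim.

*Step 3.* Choose $\eta$ with $\eta^\alpha\le\varepsilon$, then $m$ with $k\log(1/\eta)+1\le\varepsilon m$, then $\eta'$. Next choose $j$ with $\nu(\mu_{s+1,j}\ge\eta')\le\varepsilon$ and $\langle\nu,D_{j,1}\rangle\le\ell+\varepsilon$. By (4.4), (4.6), Lemma 4.3 and Step 1, for small $t$ and large $n$,
$$|\langle\mathfrak m_n,D_{n,m}\rangle-m\ell|\le C\varepsilon m,$$
with $C$ independent of $\varepsilon$. As $0\le D_{n,m}\le Cm$,
$$Z_{n+m}/Z_n=\langle\mathfrak m_n,e^{tD_{n,m}}\rangle\le\exp(tm\ell+C|t|\varepsilon m+Ct^2m^2).$$
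For small $t$ of either sign, we get $Z_n=O(e^{tn\ell+C|t|\varepsilon n})$. By Lemma 4.1 the same bound holds for $\int w_nR\wedge T_n^s$. Markov's inequality gives the result with a fixed multiple of $\varepsilon$ in place of $\varepsilon$. ∎

Let $G^c_n(\eta)$ be the set of points whose tangent space contains subspaces $F^-$ and $F^+$, of dimensions $p$ and $s$, such that
$$\sum_{n/3\le i\le n}|v|_i^2\le\eta^2\Theta_n(v)\ \text{ on }F^-,\qquad\sum_{0\le i\le2n/3}|v|_i^2\le\eta^2\Theta_n(v)\ \text{ on }F^+.$$
For the metric $\Theta_n$, unit vectors of $F^-$ and $F^+$ have scalar product at most $2\eta$. If $\eta\le1/4$, the two spaces are therefore complementary, and every vector satisfies
$$|v|_{\lfloor n/2\rfloor}\le4\eta\sqrt{n+1}\max_{0\le i\le n}|v|_i.\tag{4.7}$$

**Proposition 4.5.** *For some $\delta>0$, the complements of $G^c_n(e^{-\delta n})$ are negligible. So are the sets $\{\sigma_{s+1,n}^2>e^{-cn}\}$.*

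*Proof.* Choose $b>0$ with $c\pm b\in\mathcal I$, and $\varepsilon>0$ much smaller. Let $\Theta^\pm$ be the forms $\Theta_n$ for the parameters $c\pm b$, and let $\Theta=\Theta_n$. By Proposition 4.4 and Lemma 4.3, outside negligible sets,
$$\det(\Theta^\pm/\Theta)\le e^{\pm sbn+\varepsilon n},\qquad\mu_{s,n}\ge e^{-\varepsilon n}.$$

The eigenvalues of $\Theta^+/\Theta$ are at least $1$, and the $s$ largest are at least $e^{bn}\mu_{s,n}$. Hence $\Theta^+\le e^{C\varepsilon n}\Theta$ on a $p$-dimensional space $F^-$.

By Cauchy–Schwarz, $\Theta(v)^2\le\Theta^+(v)\Theta^-(v)$. So $p$ eigenvalues of $\Theta^-/\Theta$ are at least $e^{-C\varepsilon n}$. All its eigenvalues are at least $e^{-bn}$. The determinant bound then gives $\Theta^-\le e^{-bn+C\varepsilon n}\Theta$ on an $s$-dimensional space $F^+$. These spaces satisfy the definition with $\eta^2=e^{-bn/3+C\varepsilon n}$.

Finally, on $F^-$, half of $\Theta(v)$ comes from the indices $i\le C\varepsilon n/b$. Hence $\Theta(v)\le e^{C\varepsilon n/b}|v|_0^2$, and $|v|_n^2\le e^{-bn}\Theta^+(v)\le|v|_0^2$. This bounds $\sigma_{s+1,n}$. ∎

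## 5. Hyperbolicity and speed of convergence

**Theorem 5.1.** *We have $\chi_{s+1}<0$. The sequences $e_n$ and $a_n(V)$, for $V\subset O$ compact, decay exponentially.*

We need three lemmas. Put $\mathfrak m=K_{1/4}\tau\wedge T^s$ and $X_{q,n}=2\log(\sigma_{1,n}\cdots\sigma_{q,n})$.

**Lemma 5.2.** *There is a sequence $\kappa_n\to+\infty$ such that $2n(\chi_1+\dots+\chi_{s+1})\le\langle\mathfrak m,X_{s,n}\rangle-\kappa_n$.*

*Proof.* By (4.1), the continuous function
$$h=\log\big(\varepsilon+\omega_n^{s+1}\wedge\omega^{p-1}/\omega^k\big)-4k(g+g\circ f^n)$$
satisfies $dd^ch\ge-4k(1+d^n)T$. Since $T^{s+1}=0$ on $U$, we have $dd^c(hT^s)\ge0$ there. So $z\mapsto\langle\theta_{z*}\tau\wedge T^s,h\rangle$ is psh, as one sees by first regularizing $\tau$. The submean inequality gives, as $\varepsilon\to0$,
$$\langle\nu,X_{s+1,n}\rangle\le\langle\mathfrak m,X_{s+1,n}\rangle+C.$$
By subadditivity and Jensen's inequality,
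$$2n(\chi_1+\dots+\chi_{s+1})\le\langle\mathfrak m,X_{s,n}\rangle+\log\langle\mathfrak m,\sigma_{s+1,n}^2\rangle+C.$$

Let $\xi$ be a cut-off in $O$, equal to $1$ on $\overline W_{1/4}\cdot E$. The trace of $\omega_n$ on any $p$-plane is at least $\sigma_{s+1,n}^2$. Therefore
$$\langle\mathfrak m,\sigma_{s+1,n}^2\rangle\le C\int\xi\,T^s\wedge\omega_n\wedge\omega^{p-1}=-C\langle dd^c\xi\wedge\omega^{p-1}\wedge T^s,g\circ f^n\rangle.$$
By the first assertion of Lemma 3.1, $dd^c\xi\wedge\omega^{p-1}$ is a multiple of a difference of two elements of $\mathcal C(\overline O)$. So the right side tends to $0$ by Proposition 3.3. ∎

**Lemma 5.3.** *For $c\in\mathcal I$ and $e^{-n}\le r\le1/4$,*
$$M_n\le C\Delta_n\log(1/r)+C_c\,n\big((e^{-cn}r^\alpha)^{1/2}+e^{-\delta_cn}\big),$$
*where $C$ and $\alpha$ do not depend on $c$.*

*Proof.* Fix $|z|=1$ and use (2.4) for the disc $\theta_{\zeta z}$. The function $v(\zeta)=\Phi_n((\theta_{\zeta z})_*\tau)$ is subharmonic, uniformly bounded and $C^n$-Lipschitz, with $v(0)=0$. By Jensen's formula and (3.1), it suffices to show that
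$$\int\xi\,dd^cv\le C_c\big((e^{-cn}r^\alpha)^{1/2}+e^{-\delta_cn}\big).\tag{5.1}$$
Here $\xi(\zeta)=\xi_0(\zeta/r)$ is a cut-off equal to $1$ for $|\zeta|\le r$ and supported in $\{|\zeta|<2r\}$.

First we claim that
$$\int_{|\zeta|<2r}\tau\wedge F^*(\omega\wedge T_n^s)\le Cr^\alpha.\tag{5.2}$$
Insert the cut-off $\xi(\zeta/2)$, whose Laplacian has bounded mass. By integration by parts, replacing $T_n$ by $T_l$, with $l\le n$, costs $O(d^{-l})$. The resulting integral is at most $C^{l+1}r^2$. Optimizing in $l$ proves (5.2).

The left side of (5.1) equals $-\int d\xi\wedge\tau\wedge F^*L^nd^c\phi$. By Cauchy–Schwarz, a Borel set $Y\subset\{|\zeta|<2r\}\times\mathbb P^k$ contributes at most
$$C\Big(\int_Y\tau\wedge F^*L^n\omega^{s+1}\Big)^{1/2}\Big(\int_Yd\xi\wedge d^c\xi\wedge\tau\wedge F^*T_n^s\Big)^{1/2}.$$
Both integrals are bounded, the first because $v$ is bounded.

On $Y=\{\sigma_{s+1,n}^2\circ F>e^{-cn}\}$, the second integral is exponentially small. This is Proposition 4.5 for the currents $(\theta_{\zeta z})_*\tau$. On the complement, use $\omega_n^{s+1}\le C\sigma_{s+1,n}^2\,\omega\wedge\omega_n^s$ and (5.2): the first integral is at most $Ce^{-cn}r^\alpha$. ∎

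**Lemma 5.4.** *For $c\in\mathcal I$, we have $\langle\nu,D_{m,1}\rangle\le\ell+Ce^{-\delta m}$.*

*Proof.* Let $\eta=e^{-\delta m}$, and assume $x\in G_m^c(\eta)$ and $f(x)\in G_{m-1}^c(\eta)$. Give the tangent space at $f(x)$ the norm $\|w\|_*^2=e^c\Theta_{m-1}(w)$.

For $v\in F^+(x)$ we have $\|Dfv\|_*^2=\Theta_m(v)-|v|_0^2\ge(1-\eta^2)\Theta_m(v)$. So $Df(F^+(x))$ has dimension $s$, and it is orthogonal to $F^-(f(x))$ up to $O(\eta)$. Every $w$ with $\|w\|_*=1$ can thus be written $w=w^-+Dfv$, with $w^-\in F^-(f(x))$, $\|w^-\|_*\le2$ and $\Theta_m(v)\le1+C\eta$.

Since $e^{cm/2}\|Df^{m-1}w^-\|\le2\eta$, formula (4.3) gives $P_{m-1}(f(x))\le P_m(x)+C\eta$. Hence $D_{m-1,1}(f(x))\le D_{m,1}(x)+C\eta$. By Proposition 4.5,
$$\langle\nu,D_{m-1,1}\rangle-\langle\nu,D_{m,1}\rangle\le Ce^{-\delta m}.$$
Sum these inequalities from $m+1$ to infinity. ∎

*Proof of Theorem 5.1.* The functions $X_{s,n}$ are upper semicontinuous and subadditive, and $f_*^j\mathfrak m\to\nu$. Hence $\limsup\frac1n\langle\mathfrak m,X_{s,n}\rangle\le2(\chi_1+\dots+\chi_s)$. Lemma 5.2 gives $\chi_{s+1}\le0$, so $\mathcal I\supset(-\log d,0)$.

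Apply Lemma 5.3 with $c=-\varepsilon$ and $r=e^{-2\varepsilon n/\alpha}$. For large $n$ we get
$$M_{n+J}\le\Big(1-\frac1{C\varepsilon n}\Big)M_n+O(e^{-\delta_\varepsilon n}),$$
with $C$ independent of $\varepsilon$. As $\varepsilon$ is arbitrarily small, $M_n$ decays faster than every power of $n$. By (3.2) and (2.1), so does $|f_*^n\mathfrak m-\nu|$.

Fix $c\in\mathcal I$ and put $m_j=\lceil(2/\delta)\log j\rceil$, with $\delta$ from Lemma 5.4. Since $\Theta_m\geq\omega$, we have $\|D_{m,1}\|_{C^2}\le C^m$. By (4.4), for large $j$,
$$\langle\mathfrak m,D_{j,1}\rangle\le\langle\nu,D_{m_j,1}\rangle+C^{m_j}|f_*^{j-m_j}\mathfrak m-\nu|\le\ell+Cj^{-2}.$$
Sum over $j$ and use $X_{s,n}\le u_n-scn$. This gives
$$\langle\mathfrak m,X_{s,n}\rangle\le2n(\chi_1+\dots+\chi_s)+C.$$
Lemma 5.2 now gives $2n\chi_{s+1}\le C-\kappa_n$, so $\chi_{s+1}<0$.

We may then apply Lemma 5.3 with $c>0$ and $r=1/4$. It gives $M_n\le C(M_n-M_{n+J})+Ce^{-\delta n}$, so $M_n$ decays exponentially. Conclude with (3.1) and (3.2). ∎

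## 6. Equidistribution of saddle periodic points

### 6.1. Fixed points of the perturbed maps

For $\theta\in W_{1/2}$, let $\mathrm{Fix}_n(\theta)$ be the set of fixed points of $\theta\circ f^n$ in $O$, counted with multiplicity. It is finite and contained in $\overline W_{1/2}\cdot E\Subset O$. Its cardinality is therefore independent of $\theta$.

**Proposition 6.1.** *There are $\varepsilon,\delta>0$ such that, for $r=e^{-\varepsilon n}$, $n$ large and $0\le j\le n$,*
$$\Big|d^{-sn}\,\mathbb E_r\sum_{x\in\mathrm{Fix}_n(\theta)}\psi(f^jx)-\langle\nu,\psi\rangle\Big|\le Ce^{-\delta n}\|\psi\|_{C^2}.$$

*Proof.* Assume $\|\psi\|_{C^2}\le1$. Let $\xi$ be a cut-off in $O$, equal to $1$ on $\overline W_{1/2}\cdot E$. For $S_n=\Lambda^n((\psi\circ f^j)\xi\Omega)$ we have
$$|S_n-\langle S_n,\omega^s\rangle\tau|\le Ce^{-\delta(n-j)}\|\Omega\|_{C^1}.\tag{6.1}$$
Indeed, by linearity we may assume $\psi,\Omega\ge0$. If $i$ is a small fixed fraction of $n-j$, then (2.3) shows that $S_{n-i}/(C\|\Omega\|_{C^1})\in\mathcal S_i$. Theorem 5.1 then applies.

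By Lemma 2.2 and Theorem 5.1, the normalized expectation equals
$$\sum\nolimits'\big\langle\Lambda^n((\psi\circ f^j)\xi\Omega_i),\beta_i\big\rangle=\sum\nolimits'\big\langle\Lambda^j(\xi\Omega_i),\psi L^{n-j}\beta_i\big\rangle\tag{6.2}$$
up to $O(r^{-C}e^{-\delta n})$. Fix a small $\gamma>0$.

Suppose first $n-j\ge\gamma n$. Apply (6.1) to the left side of (6.2) and use (2.5). Up to $O(r^{-C}e^{-\delta n})$, we obtain $\langle\Lambda^jK_r\tau\wedge T_{n-j}^s,\psi\rangle$. Since $|K_r\tau-\tau|\le Cr$,
$$|\Lambda^jK_r\tau-\tau|\le C\min(C^jr,e^{-\delta j})\le Cr^\alpha.$$
By (2.1), the result is $\langle\nu,\psi\rangle+O(r^\alpha+d^{-\gamma n})$.

Suppose now $n-j<\gamma n$. Apply (6.1) to the currents $\Lambda^j(\xi\Omega_i)$ on the right side of (6.2). The test forms cost a factor $C^{\gamma n}$, which is absorbed if $\gamma$ is small. By (2.5), up to $O(r^{-C}e^{-\delta n})$, we obtain
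$$\mathbb E_r\big\langle\tau\wedge\big(d^{j-n}f^{(n-j)*}\theta^*T_j\big)^s,\psi\big\rangle.$$
As $g$ is Hölder, $d^{j-n}f^{(n-j)*}\theta^*T_j=T+dd^ch$ with $\|h\|_\infty\le C(r^\alpha+d^{-j})$. Integration by parts gives $\langle\nu,\psi\rangle+O(r^\alpha+d^{-j})$.

All the errors are exponentially small if $\varepsilon$ is small. ∎

### 6.2. A closing lemma

Let $0<\gamma_+<\frac12\log d$ and $0<\gamma_-<-\chi_{s+1}$. From now on $c$ takes the three values $0,-2\gamma_+,2\gamma_-$, which lie in $\mathcal I$. Write $G_m^c=G_m^c(2/m)$.

The forms $e^{ci}\omega_i$, $i\le m$, are $C^m$-Lipschitz, and $\Theta_m\ge\omega$. So, for large $B_0$ and $m$, the $B_0^{-m}$-neighbourhood of $G_m^c(1/m)$ lies in $G_m^c$. By Proposition 4.5, there are smooth functions $\psi_m\ge0$, equal to $1$ outside $G_m^c$, with
$$\|\psi_m\|_{C^2}\le CB_0^{2m},\qquad\langle\nu,\psi_m\rangle\le Ce^{-\delta m}.\tag{6.3}$$

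**Lemma 6.2.** *The following holds if $B_0$, and then $\bar m$, are large. Let $(x_j,m_j)_{j\in\mathbb Z}$ be an $n$-periodic sequence of points and integers $m_j\ge\bar m$, with $|m_i-m_j|\le1$ whenever $|i-j|\le m_j$. Put $r_j=B_0^{-m_j}$, and assume that for all $j$*
$$\operatorname{dist}(f(x_j),x_{j+1})\le r_j^3,\qquad x_{j-\lfloor m_j/2\rfloor}\in G^0_{m_j}.$$
*Then there is a unique orbit $(y_j)_{j\in\mathbb Z}$ with $\operatorname{dist}(y_j,x_j)\le r_j$ for all $j$. It satisfies $\operatorname{dist}(y_j,x_j)\le r_j^2$, and $y_0$ is a simple fixed point of $f^n$.*

*The same holds for the system in which $f$ is replaced, at one step $j$ of each period, by $\theta_z\circ f$ with $|z|\le r_j^3$.*

*Proof.* Use unitary images of a standard affine chart, centred at the $x_j$. The orbit equation reads $\mathcal Lv=\mathcal N(v)$, where $(\mathcal Lv)_j=v_{j+1}-A_jv_j$ and $A_j$ is the differential of $f$ at $x_j$ in these charts. With or without $\theta_z$, we have $|\mathcal N_j(0)|\le Cr_j^3$, and $\mathcal N_j$ is $Cr_j$-Lipschitz on $\{|v_j|\le2r_j\}$.

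On the window of length $m_j$ starting at $j-\lfloor m_j/2\rfloor$, the products of the $A_i$ differ from the derivatives along the true orbit by at most $C^{m_j}B_0^3r_j^3$. So (4.7) gives, for every sequence $v$,
$$|v_j|\le Cm_j^{-1/2}\max_{|i-j|\le m_j}|v_i|+C^{m_j}\max_{|i-j|\le m_j}|(\mathcal Lv)_i|.$$
Put $\|v\|_a=\sup_jr_j^{-a}|v_j|$. On each window $r_i/r_j\le B_0$. Hence $\|v\|_a\le\|\mathcal Lv\|_{a+1/2}$ for bounded $v$ and $a=1,2$.

In particular $\mathcal L$ is injective, hence invertible, on the finite-dimensional space of $n$-periodic sequences. There, $\mathcal L^{-1}\mathcal N$ is a contraction of the ball $\|v\|_2\le1/2$. This gives existence and simplicity. Two solutions $v,v'$ with $\|v\|_1,\|v'\|_1\le2$, periodic or not, satisfy $\|v-v'\|_1\le CB_0^{-\bar m/2}\|v-v'\|_1$. So they coincide. ∎

**Proposition 6.3.** *Counting with multiplicity, $\big|d^{-sn}\sum_{x\in\mathrm{Per}_n(O)}\delta_x-\nu\big|\le Ce^{-\delta n}$.*

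*Proof.* Take $r$ as in Proposition 6.1, and $m=\lfloor\gamma n\rfloor$ with $\gamma$ small. Call $x\in\mathrm{Fix}_n(\theta)$ *regular* if $f^j(x)\in G_m^0$ for $0\le j<n$. Let $b(\theta)$ be the number of other points. By Proposition 6.1 and (6.3),
$$d^{-sn}\mathbb E_rb\le Cn(e^{-\delta m}+B_0^{2m}e^{-\delta n}),$$
which is exponentially small.

For $\theta\in W_r$, the orbit of a regular point satisfies the hypotheses of Lemma 6.2 with $m_j=m$. We thus map the regular points into $\mathrm{Per}_n(O)$, moving each by at most $B_0^{-2m}$. By the perturbed version of the lemma, regular points are simple and this map is injective. Since $\#\mathrm{Fix}_n(\theta)=\#\mathrm{Per}_n(O)=O(d^{sn})$,
$$\Big|\sum_{\mathrm{Per}_n(O)}\psi-\sum_{\mathrm{Fix}_n(\theta)}\psi\Big|\le C\|\psi\|_{C^1}\big(b(\theta)+d^{sn}B_0^{-2m}\big).$$
Average over $\theta$ and use Proposition 6.1 with $j=0$. ∎

### 6.3. Multipliers and support

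**Proposition 6.4.** *All points of $\mathrm{Per}_n(O)$, except $O(d^{sn}e^{-\delta n})$ counted with multiplicity, lie in $\operatorname{supp}\nu$ and have $s$ multipliers of modulus $>e^{n\gamma_+}$ and $p$ of modulus $<e^{-n\gamma_-}$.*

*Proof.* By Proposition 6.3 and (6.3), for large $m$ and all $j,n$,
$$d^{-sn}\#\{x\in\mathrm{Per}_n(O):f^j(x)\notin G_m^c\}\le C(e^{-\delta m}+B_0^{2m}e^{-\delta n}).\tag{6.4}$$
Take $m=\lfloor\gamma'n\rfloor$ with $\gamma'$ small. We may restrict to those $x$ whose whole orbit lies in $G_m^c$ for the three values of $c$.

*Multipliers.* By (4.7), any orbit of tangent vectors over the orbit of $x$ satisfies
$$|v|_{j+\lfloor m/2\rfloor}\le\tfrac12\max_{j\le i\le j+m}|v|_i.$$
So there is no non-zero bounded bi-infinite orbit, and $e^{cn/2}D_xf^n$ has no eigenvalue of modulus one.

For $v\neq0$ in its contracting space, $\max_{i\ge0}|v|_i$ is attained at an index $i<m/2$. Hence $v\notin F^+$, and this space has dimension at most $p$. For $v\ne0$ in its expanding space, $\max_{-\infty<i\le m}|v|_i$ is attained at an index $i>m/2$. Hence $v\notin F^-$, and this space has dimension at most $s$. The dimensions are therefore exactly $p$ and $s$. Taking $c=-2\gamma_+$ and $c=2\gamma_-$ gives the claim.

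*Support.* Keep $n,m$ fixed and let $n'\to\infty$. For $j\in\mathbb Z/n'\mathbb Z$, let $|j|$ be its distance to $0$, and put
$$m_j=\max\big(m,\lceil(3/\delta)\log(1+|j|)\rceil\big).$$
For large $m$, these integers vary slowly, as Lemma 6.2 requires. Let $\mathcal Y_{n'}$ be the set of $y\in\mathrm{Per}_{n'}(O)$ whose periodic orbit satisfies $y_{j-\lfloor m_j/2\rfloor}\in G^0_{m_j}$ for all $j$. Let $\nu'\le\nu$ be a limit value of $d^{-sn'}\sum_{y\in\mathcal Y_{n'}}\delta_y$. Summing (6.4) over $j$ gives $\|\nu'\|\ge1-Ce^{-\delta m/2}$.

By Proposition 6.3, the number of $x\in\mathrm{Per}_n(O)$ at distance $\ge B_0^{-3m}$ from $\operatorname{supp}\nu'$ is at most $Cd^{sn}(e^{-\delta m/2}+B_0^{6m}e^{-\delta n})$. We discard them. For a remaining $x$, there is $\eta>0$ such that, for infinitely many $n'$, at least $\eta d^{sn'}$ points $y\in\mathcal Y_{n'}$ lie within $B_0^{-3m}$ of $x$.

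Fix $l\geq 1$. Follow the orbit of $x$ for $2ln$ steps, then that of such a $y$ for $n'$ steps. Lemma 6.2 applies to this periodic pseudo-orbit, with windows $m$ on the first part and $m_j$ on the second. It gives an orbit $(z_j)$ of period $2ln+n'$. By the uniqueness assertion applied to the orbit of $y$, distinct $y$ give distinct points $z_{ln}$.

Let $V$ be a closed neighbourhood of $x$. By compactness and the uniqueness assertion applied to the orbit of $x$, all these points $z_{ln}$ lie in $V$ if $l$ is large. Letting $n'\to\infty$ in Proposition 6.3 gives $\nu(V)\ge\eta d^{-2sln}>0$. So $x\in\operatorname{supp}\nu$. ∎

## 7. Proof of Theorem 1.2

Assume first that $\mathcal A$ is the attracting set of $U$. In this section $W$ is so small that $\overline W\cdot\overline W\cdot f(\overline U)\subset U$. Then $\theta\circ f^n$ has $\#\mathrm{Per}_n(\mathcal A)$ fixed points in $U$ for every $\theta\in W$, with multiplicities. Lemma 2.2 gives
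$$\#\mathrm{Per}_n(\mathcal A)=O(d^{sn}).\tag{7.1}$$

### 7.1. The family of attracting currents

Let $\tau\in\mathcal C(\mathcal A)$ satisfy (1.1). Replace $D$ by $D\cap U$, and let $O$ be the region of Section 3 for $f^q$. Since $f$ is finite, $\operatorname{supp}\Lambda^j\tau=f^j(\operatorname{supp}\tau)$. By Proposition 3.3, $\Lambda^{q-1}\tau$ satisfies (1.1) on $f^{-1}(O)$. So $\Lambda$ permutes the elementary attracting currents of $\mathcal A$.

We may also take $q$ equal to the period $q'$. Indeed, write $q=bq'$ and choose open sets $O=V_0\Supset\dots\Supset V_{b-1}\supset f^q(\overline O)$. Then $\bigcap_{i<b}f^{-iq'}(V_i)$ is a trapping region for $f^{q'}$ containing $\operatorname{supp}\tau$. Proposition 3.3 gives (1.1) on it.

Thus Sections 3 to 6 apply to each $\tau_i$, with the map $f^{q_i}$ and a region $O_i\subset U$. For $i\ne j$, Proposition 3.3 shows that $\mathcal C(O_i\cap O_j)$ is empty. By Theorem 2.1,
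$$O_i\cap O_j\cap\operatorname{supp}T^s=\emptyset.\tag{7.2}$$
In particular the $\nu_i$ have disjoint supports. By Proposition 6.3 and (7.1), there are finitely many of them, and by Theorem 2.1 at least one. The assertion on their exponents is (4.5) and Theorem 5.1.

### 7.2. The basins carry the Green current

Let $q$ be a common multiple of the $q_i$. Put
$$\mathcal B_i=\bigcup_nf^{-qn}(O_i),\qquad Y_i=\mathbf 1_{\mathcal B_i}T^s,\qquad Y_0=T^s-\sum_{i\geq1}Y_i.$$
By (7.2), $Y_0\ge0$.

**Lemma 7.1.** *On $U$, the currents $Y_i$ are closed and $Y_0=0$.*

*Proof.* Replace $f$ by $f^q$. Let $\xi$ be a cut-off in $O_i$, equal to $1$ near $f(\overline O_i)$. Then $\xi\circ f^n\to\mathbf 1_{\mathcal B_i}$. On a compact set $V\subset U$, the squared mass of $d(\xi\circ f^n)\wedge T^s$ is at most
$$C\Big(\int_VT^s\wedge\omega_n\wedge\omega^{p-1}\Big)\,(T^s\wedge\omega^p)\big(f^{-n}(\operatorname{supp}d\xi)\big).$$
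The first factor is bounded, since $T^s\wedge\omega_n=-dd^c((g\circ f^n)T^s)$ on $U$. The second tends to $0$, since the sets $f^{-n}(\operatorname{supp}d\xi)$ are disjoint. So the $Y_i$, and $Y_0$, are closed.

Let $\Omega$ be a smooth positive $(p,p)$-form compactly supported in $U$, with $\pm dd^c\Omega\le C_\Omega\omega^{p+1}$. We claim that, for $n\ge1$,
$$\langle Y_0,K\Lambda^n\Omega\rangle\ge\langle Y_0,\Omega\rangle-CC_\Omega d^{-n}.\tag{7.3}$$
The form $\Omega'=K_r\Lambda^n\Omega$ satisfies $\pm dd^c\Omega'\le R'$, where $R'$ is smooth, positive and closed, of mass $C_\Omega d^{-n}$. Put $v(\zeta)=\langle Y_0,(\theta_{\zeta z})_*\Omega'\rangle$. Since $Y_0$ is closed and $0\le Y_0\le T^s$, Stokes' formula gives, as in (2.4),
$$\pm dd^cv\le\pi_*(R'\wedge F^*T^s).$$
Write $T=\omega+dd^cg$. The right side is then a measure of density $O(\|R'\|)$ plus $dd^c$ of a function of size $O(\|R'\|)$. So the circle means of $v$ equal $v(0)+O(\|R'\|)$. Therefore
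$$\langle Y_0,K\Omega'\rangle\ge\langle Y_0,\Omega'\rangle-CC_\Omega d^{-n}.$$
Let $r\to0$. The form $\Lambda^n\Omega$ is smooth off the critical values of $f^n$. Off the critical set, which $T^s$ does not charge, we have $f^{n*}Y_0=d^{sn}Y_0$. Fatou's lemma gives $\liminf\langle Y_0,\Omega'\rangle\ge\langle Y_0,\Omega\rangle$, and (7.3) follows.

Suppose $Y_0\ne0$ on $U$. It is the restriction of $T^s$ to a Borel set. So we can choose $\Omega$ with $\langle T^s,\Omega\rangle=1$ and $\langle Y_0,\Omega\rangle$ arbitrarily close to $1$. By (2.3), the limit values of $\Lambda^n\Omega$ lie in $\mathcal C(\mathcal A)$. By (7.3) and compactness, some $S\in\mathcal C(\mathcal A)$ satisfies $\langle Y_0,KS\rangle=1$.

Put $R_j=(K\Lambda)^jKS$. By (7.3) with $C_\Omega=0$, we have $\langle Y_0,R_j\rangle=1$ for all $j$. Hence $\langle Y_i,R_j\rangle=0$ for $i\ge1$. The form $R_j$ is strictly positive on $V^j$, where $V^0=W\cdot\operatorname{supp}S$ and $V^{j+1}=W\cdot f(V^j)$.

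So all $Y_i$, $i\ge1$, vanish on the trapping region $\bigcup_jV^j$. This region supports $S$, hence some $\tau_i$ by Theorem 2.1. It then contains $\operatorname{supp}\nu_i\subset\operatorname{supp}Y_i$, a contradiction. ∎

### 7.3. The number of periodic points

For every smooth $(p,p)$-form $\Omega$ compactly supported in $U$,
$$\Lambda^n\Omega-\sum_i\langle Y_i,\Omega\rangle\Lambda^n\tau_i\to0.\tag{7.4}$$
Indeed, we may assume $\Omega\ge0$, so that $\|\Lambda^n\Omega\|\to\langle T^s,\Omega\rangle$. By Lemma 7.1, cut-offs reduce us to the case where $\Omega$ is supported in one $\mathcal B_i$. The limit values of $\Lambda^{qn}\Omega$ are then closed and supported in $O_i$. Each is the image of another one by an arbitrarily high power of $\Lambda^q$. By Proposition 3.3, they all equal $\langle T^s,\Omega\rangle\tau_i$.

Apply (7.4) to $\Omega=dd^c\xi\wedge\omega^{p-1}$, with $\xi$ a cut-off in $U$, and test against $\phi$. Since the $Y_i$ are closed, $a_n(V)\to0$ for every compact $V\subset U$.

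Now apply Lemma 2.2 to a cut-off equal to $1$ on $\overline W\cdot f(\overline U)$. Take $r$ fixed and so small that each $K_r\tau_i$ is supported in $O_i$. By (7.4), (2.5) and (7.2),
$$d^{-sn}\#\mathrm{Per}_n(\mathcal A)=\sum_i\langle Y_i,K_r\Lambda^n\tau_i\rangle+o(1)=N_n+o(1),\qquad N_n=\#\{i:q_i\mid n\}.$$

Let $X\subset U$ be a compact smoothly bounded neighbourhood of $f(\overline U)$. The index of an isolated fixed point of a holomorphic map is its multiplicity. So the Lefschetz–Hopf formula [Dol, VII.6] reads
$$\#\mathrm{Per}_n(\mathcal A)=\sum_j(-1)^j\operatorname{tr}\big(f^{n*}|H^j(X,\mathbb C)\big).$$
Since $N_n$ is periodic, $d^{-sn}\#\mathrm{Per}_n(\mathcal A)-N_n$ is a finite sum $\sum_jc_j\lambda_j^n$, with distinct $\lambda_j$ and $c_j\neq0$. This sum tends to $0$. Inverting a Vandermonde matrix shows that each $\lambda_j^n$ tends to $0$. Hence
$$d^{-sn}\#\mathrm{Per}_n(\mathcal A)=N_n+O(e^{-\delta n}).\tag{7.5}$$

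*End of the proof of Theorem 1.2.* Suppose $q_i\mid n$. By Propositions 6.3 and 6.4 for $f^{q_i}$, the measure $d^{-sn}\sum\delta_x$, summed over $\mathrm{Sad}_n\cap\operatorname{supp}\nu_i$, is exponentially close to $\nu_i$. These $N_n$ sets are disjoint and consist of simple fixed points. By (7.5), the other points of $\mathrm{Per}_n(\mathcal A)$ have total multiplicity $O(d^{sn}e^{-\delta n})$. This proves the theorem for attracting sets.

A quasi-attractor $\mathcal A$ of dimension $s$ is a decreasing intersection of attracting sets $\mathcal A_j$ of dimension $s$. Their finite sets of elementary attracting currents decrease. For large $j$, these currents are thus all supported in $\mathcal A$. Then $\mathrm{Sad}_n\subset\mathrm{Per}_n(\mathcal A)\subset\mathrm{Per}_n(\mathcal A_j)$, and the result for $\mathcal A_j$ applies. ∎

## 8. Further remarks

### 8.1. The rate is not uniform

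**Proposition 8.1.** *For every $\lambda_0\in(1/2,1)$, some quadratic endomorphism of $\mathbb P^2$ has an attracting set for which Theorem 1.2 fails with any $\lambda<\lambda_0$.*

*Proof.* Choose $\rho,\varepsilon>0$ with $\rho^2+\lambda_0\rho+\varepsilon<\rho$, and let
$$f[z:w:t]=[z^2:w^2+\lambda_0wt+\varepsilon zt:t^2].$$
Then $U=\{|w|<\rho\max(|z|,|t|)\}$ is a trapping region of dimension one. By the Schwarz lemma, it contains exactly one fixed point of $f^n$ above each fixed point of $z\mapsto z^{2^n}$ in $\mathbb P^1$. So $N=1$; call the limit measure $\nu$.

Above a periodic orbit $(z_j)$ of the unit circle, in the chart $t=1$, iterate $w_{j+1}=w_j^2+\lambda_0w_j+\varepsilon z_j$. This expresses $w_0$ as a power series in $z_{-1},z_{-2},\dots$, independent of $n$. Its coefficients are non-negative, with sum at most $\rho$. The coefficient of $z_{-n}$ is $\varepsilon\lambda_0^{n-1}$.

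Multiply a monomial by $\bar z_0$ and average over the $2^n-1$ periodic points of the circle. The average is $0$ or $1$. Either it is $1$ for all $n$, or it is $0$ for all large $n$. For a fixed $j\geq1$, the term $z_{-j}\bar z_0$ is of the second kind, but its average is $1$ when $n=j$.

Let $\psi$ be a smooth function equal to $\operatorname{Re}(w\bar z)$ on the part of $U$ above the circle. We obtain
$$2^{-n}\sum_{x\in\mathrm{Per}_n(U)}\psi(x)-\langle\nu,\psi\rangle\ge\varepsilon\lambda_0^{n-1}-O(2^{-n}).\qquad∎$$

### 8.2. The role of the trapping region

Invariance and disjointness from $\operatorname{supp}T^{s+1}$ do not suffice to produce saddles. Consider $(z,w)\mapsto(z^2,e^{2\pi i\vartheta}w+w^2)$ with $\vartheta$ Diophantine. The circle $\{|z|=1,\ w=0\}$ is disjoint from $\operatorname{supp}T^2$. It contains $2^n-1$ fixed points of $f^n$, none of which is a saddle.

Our proof gives no explicit value of $\lambda$.

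**Question.** Can the best $\lambda$ be bounded in terms of $d$ and the exponential decay rate of the volumes $a_n$ alone?
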